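\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\alph*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\N}{\mathbb{N}}

\title{On Fujita's Freeness Conjecture via Thresholds on the Cone}
\author{Claude}
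\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Ye and Zhu that $|K_X+L|$ is base-point free when $L$ is an ample line bundle on a smooth projective $5$-fold $X$ with degree at least $6^d$ on every $d$-dimensional subvariety. The argument works in every dimension $n$, with $n+1$ in place of $6$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, the ground field is algebraically closed of characteristic $0$, $X$ is a smooth projective variety of dimension $n\geq 2$, and $L$ is an ample line bundle on $X$. Polarized varieties are often studied through the maps defined by their adjoint linear systems, and one wants to know when these maps are morphisms. The expected answer goes back to Fujita \cite{Fuj87}.

\begin{conj}[Fujita's freeness conjecture]\label{conj}
The system $|K_X+kL|$ has no base points once $k\geq n+1$.
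\end{conj}

The cases $n=2,3,4$ were settled in \cite{Rei88}, \cite{EL93} and \cite{Kaw97}. Ye and Zhu \cite{YZ15} settled $n=5$ in a stronger form, where $kL$ is replaced by any ample line bundle of degree at least $6^d$ on every $d$-dimensional subvariety. Weaker bounds for arbitrary $n$ appear in \cite{AS95}, \cite{Hel97}, \cite{Hei02}, \cite{GL21} and \cite{Han26}. A recent preprint of OpenAI \cite{Ope26} proves Conjecture \ref{conj} in all dimensions.

The classical method constructs a divisor that is singular at a given point $x$, shrinks its minimal log canonical center step by step to $x$, and applies a vanishing theorem. The cost of each step depends on the multiplicity of the center. For this reason \cite{YZ15} needs subadjunction, bounds for minimal log discrepancies, volume estimates along Weil divisors, and a long analysis of cases.

In \cite{Ope26} the induction is replaced by an extremal problem. One minimizes an exponential average of vanishing orders over bases of $H^0(X,kL)$ and monomial valuations with real weights. If a minimizer had a center of positive dimension, a first variation along the center would contradict an estimate coming from the Brunn--Minkowski inequality. Two further constructions are then required. The minimum is shown to exist by coercivity estimates and retraction to a log resolution. Afterwards the minimizer is converted into a rational boundary suitable for vanishing, by means of a supporting functional on a family of polytopes and a perturbation.

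We keep the first variation and the Brunn--Minkowski inequality, and change the extremal problem so that both constructions become unnecessary. The idea is to work on the total space $Y$ of $L^{-1}$, whose ring of functions is the section ring $R$ of $L$. For a divisor $E$ over $Y$, let $S_m(E)$ be the sum of the $m$ smallest orders of vanishing of $R$ along $E$, counted with multiplicity, and let $A(E)$ be the log discrepancy. We maximize
\[
S_m(E)/A(E).
\]
The maximum is the reciprocal of the log canonical threshold of a single ideal of $R$. So it is attained by a divisor, and every divisor computing this threshold is again a maximizer. If all maximizers are centered at $x$, the non-klt locus is therefore already isolated at $x$, and no tie-breaking is needed. Since $Y\to\Spec R$ is birational, the vanishing theorem applies whatever the value of the threshold is. Finally, all degrees of $R$ are treated together, and the Brunn--Minkowski estimates simply add up.

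\begin{mainthm}
Let $x\in X$ be a closed point, and suppose that
\begin{equation}\label{hyp}
L^d\cdot Z\geq (n+1)^d
\end{equation}
for every subvariety $Z\subseteq X$ of dimension $d\geq1$ that contains $x$. Then $x$ is not a base point of $|K_X+L|$.
\end{mainthm}

Taking $n=5$ and letting $x$ vary gives the Main Theorem of \cite{YZ15}. Applying the statement to $kL$ recovers Conjecture \ref{conj}, which is the form in which the result of \cite{Ope26} is stated. The proof uses the standard facts collected in Theorem \ref{standard} and the Brunn--Minkowski inequality, and it uses no result of \cite{YZ15} or \cite{Ope26}.

Several of its ideas are borrowed. The overall plan is that of \cite{Ope26}, and so are the use of flag varieties and the prototypes of Lemmas \ref{gap}, \ref{upper}, \ref{lower} and \ref{hilbert}. Specializing from a general point of a center is due to Angehrn and Siu \cite{AS95}. The count of leading forms in the proof of Lemma \ref{gap} is a variant of a technique of Fujita \cite{Fuj93}. The ratio $S_m/A$ is a finite-level version of a negative power of Li's normalized volume \cite{Li18}, akin to the invariants of \cite{FO18}, \cite{BJ20} and \cite{BL21}. The computation in Proposition \ref{away} follows Li's differentiation of the normalized volume on a cone \cite{Li17}, combined with K.~Fujita's volume estimate \cite{Fuj18}. For semigroups of leading exponents, which go back to Okounkov, see \cite{LM09} and \cite{KK12}.

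Section \ref{sec:cone} sets up the extremal problem and relates it to base points. Section \ref{sec:away} shows that at a base point the maximizers stay away from the zero section of $Y$. Section \ref{sec:center} bounds the orders of vanishing along a center from above and from below. The two bounds are compared in Section \ref{sec:proof}, which completes the proof. Appendix \ref{sec:hilbert} supplies an elementary estimate for Hilbert functions.

\section{Log canonical thresholds on the cone}\label{sec:cone}

In this section we define the invariant to be maximized and show that it is governed by a log canonical threshold. We begin with notation and known results.

Let $M$ be a smooth variety. A prime divisor $E$ over $M$ has a log discrepancy $A_M(E)$ and a center $C_M(E)$, which is a closed subvariety of $M$. For a nonzero ideal $\fa\subseteq\cO_M$ and a rational number $c>0$, let $\Nklt(\fa^c)$ be the union of the centers of all $E$ with $A_M(E)\leq c\ord_E\fa$. This is the zero set of the multiplier ideal $\mathcal J(\fa^c)$, and finitely many $E$ suffice to cover it. If $\fa$ vanishes at $y$, the log canonical threshold $\lct_y(\fa)$ is the least $c$ with $y\in\Nklt(\fa^c)$. It is a positive rational number.

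\begin{thm}\label{standard}
Let $M$, $\fa$ and $c$ be as above, and let $\Delta$ be an effective $\mathbb Q$-divisor on $M$.
\begin{enumerate}
\item \textup{(Nadel vanishing; \cite[Section 9.4]{Laz04}, \cite[Theorem 1-2-3]{KMM87}.)} Let $M\to U$ be a projective morphism onto an affine variety. Let $D$ and $H$ be divisors such that $\fa\otimes\cO_M(H)$ is globally generated and $D-cH$ is nef and big over $U$. Then $H^1(M,\cO_M(K_M+D)\otimes\mathcal J(\fa^c))=0$. In particular, an isolated point of $\Nklt(\fa^c)$ is not a base point of $|K_M+D|$.
\item \textup{(Semicontinuity; \cite[Theorem 3.1]{DK01}, \cite[Theorem 4.9]{Mus02}.)} For an algebraic family $(\fa_t)_{t\in T}$ of nonzero ideals, the set $\{(y,t)\mid y\in\Nklt(\fa_t^c)\}$ is closed in $M\times T$.
\item \textup{(\cite[Proposition 9.5.13]{Laz04}.)} If $\mult_y\Delta<1$, then $(M,\Delta)$ is klt at $y$.
\item \textup{(Inversion of adjunction; \cite[Theorem 5.50]{KM98}.)} Let $H\ni y$ be a smooth prime divisor that is not a component of $\Delta$. If $(H,\Delta|_H)$ is klt at $y$, then $(M,H+\Delta)$ is log canonical at $y$.
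\end{enumerate}
\end{thm}

Put $R_k=H^0(X,kL)$, $R=\bigoplus_{k\geq0}R_k$ and $\m=\bigoplus_{k>0}R_k$. Let
\[
Y=\Spec_X\bigoplus_{k\geq0}L^{\otimes k}
\]
be the total space of $L^{-1}$, and identify $X$ with the zero section. The morphism $Y\to\Spec R$ is projective and birational, and the preimage of the vertex is $X$ as a set. The normal bundle of $X$ is $L^{-1}$, so
\begin{equation}\label{adjunction}
K_Y|_X=K_X+L.
\end{equation}
In a local trivialization with fiber coordinate $\tau$, a section $g\in R_k$ is the function $\tau^k\bar g$ on $Y$, where $\bar g$ is its local equation on $X$.

We write $A(E)=A_Y(E)$ and $s(E)=\ord_E(X)$. We say that $E$ \emph{lies over the vertex} if $C_Y(E)\subseteq X$, that is, if $s(E)>0$. For such $E$ and any $t$, the ideal $\{g\in R\mid\ord_Eg\geq t\}$ contains a power of $\m$, so it has finite codimension $\ell_E(t)$ in $R$.

\begin{Def}
For $E$ over the vertex, define integers $0=a_1(E)<a_2(E)\leq a_3(E)\leq\cdots$ by
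\[
\#\{i\mid a_i(E)<t\}=\ell_E(t)\quad\text{for all }t,
\]
and put $S_m(E)=a_1(E)+\dots+a_m(E)$. For a closed point $z\in X$ and $m\geq2$, put
\[
f_m(z)=\sup\Big\{\frac{S_m(E)}{A(E)}\ \Big|\ z\in C_Y(E)\subseteq X\Big\}.
\]
A divisor that attains this supremum is said to \emph{compute} $f_m(z)$.
\end{Def}

Since $a_i(E)\geq t$ if and only if $\ell_E(t)\leq i-1$, we have
\begin{equation}\label{maxmin}
a_i(E)=\max\{\ord_EV\mid V\subseteq R\text{ a subspace of codimension }i-1\},
\end{equation}
where $\ord_EV=\min_{g\in V}\ord_Eg$.

Let $\cF_m$ be the set of flags of subspaces
\[
V_\bullet:\quad R=V_1\supset V_2\supset\dots\supset V_m\supseteq\m^m,\qquad \dim R/V_i=i-1.
\]
It is a partial flag variety of the finite-dimensional space $R/\m^m$, hence projective. To a flag we attach the ideal $\fa(V_\bullet)=\prod_{i=1}^m(V_i\cdot\cO_Y)$. This ideal is generated by global functions, and its zero set lies in $X$.

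\begin{lemma}\label{flag}
If $E$ lies over the vertex, then $S_m(E)=\max_{V_\bullet\in\cF_m}\ord_E\fa(V_\bullet)$.
\end{lemma}

\begin{proof}
By \eqref{maxmin}, $\ord_E\fa(V_\bullet)\leq S_m(E)$ for every flag. Choose $g\in\m$ of least order $e>0$ along $E$. The elements $1,g,\dots,g^{m-1}$ have distinct orders below $me$, so $\ell_E(me)\geq m$. The ideals $\{\ord_E\geq t\}$ with $t\leq me$ all contain $\m^m$. Refine them to a chain with one-dimensional quotients. Its first $m$ terms form a flag in $\cF_m$ with $\ord_EV_i=a_i(E)$.
\end{proof}

\begin{prop}\label{threshold}
Let $m\geq2$, and let $z\in X$ be a closed point.
\begin{enumerate}
\item Some divisor computes $f_m(z)$.
\item For every rational $\lambda>0$, the locus $\{f_m\geq\lambda\}$ is closed in $X$.
\item If $z$ is a base point of $|K_X+L|$, then $f_m(z)$ is computed by a divisor whose center on $Y$ has positive dimension.
\end{enumerate}
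\end{prop}

\begin{proof}
By Theorem \ref{standard}(b), the set
\[
P_\lambda=\{(y,V_\bullet)\in X\times\cF_m\mid y\in\Nklt(\fa(V_\bullet)^{1/\lambda})\}
\]
is closed. By Lemma \ref{flag}, its image in $X$ is the union of the centers of the divisors $E$ over the vertex with $S_m(E)\geq\lambda A(E)$.

For $\lambda<f_m(z)$, the fibers of the $P_\lambda$ over $z$ are nonempty nested closed subsets of the Noetherian space $\cF_m$. Hence they have a common point $V_\bullet$. Put $\fa=\fa(V_\bullet)$ and $c=\lct_z(\fa)$, so that $1/c\geq f_m(z)$. Every irreducible component of $\Nklt(\fa^c)$ through $z$ is the center of a divisor $E$ with $A(E)\leq c\ord_E\fa$. This divisor lies over the vertex, and
\[
\frac{S_m(E)}{A(E)}\geq\frac{\ord_E\fa}{A(E)}\geq\frac1c\geq f_m(z).
\]
So it computes $f_m(z)$, which proves (a). It follows that $\{f_m\geq\lambda\}$ is the image of $P_\lambda$. This image is closed because $\cF_m$ is projective, which proves (b).

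If every divisor computing $f_m(z)$ has center $\{z\}$, then $z$ is an isolated point of $\Nklt(\fa^c)$. Apply Theorem \ref{standard}(a) to $Y\to\Spec R$ with $D=H=0$; the zero divisor is relatively nef and big because the morphism is birational. We obtain a section of $K_Y$ that does not vanish at $z$. By \eqref{adjunction}, it restricts to a section of $K_X+L$ that does not vanish at $z$. This proves (c).
\end{proof}

\section{Moving away from the zero section}\label{sec:away}

Equality is allowed in \eqref{hyp}, so the final comparison needs a small margin from another source. We obtain it by showing that at a base point the maximizers do strictly better than the divisor $X\subset Y$. In this section we assume that $L^n\geq(n+1)^n$ and that $x$ is a base point of $|K_X+L|$.

The multiplicity of an effective divisor is at most its degree in a projective embedding. So there is a constant $C_0$ with $\ord_xg<C_0k$ for all $k>0$ and all nonzero sections $g\in R_k$. For $t\geq0$ let
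\[
\vol(t)=\lim_{k\to\infty}\frac{n!}{k^n}\,h^0\big(X,kL\otimes\m_x^{\lceil kt\rceil}\big).
\]
This is the volume of a divisor class on the blow-up of $x$. It is continuous and nonincreasing in $t$, and it vanishes for $t\geq C_0$.

\begin{lemma}\label{gap}
We have $\int_0^\infty\vol(t)\,dt>nL^n$.
\end{lemma}

\begin{proof}
For a given $k$, write $W_j=H^0(X,kL\otimes\m_x^j)$. Taking the Taylor term of degree $j$ embeds $W_j/W_{j+1}$ in the space of forms of degree $j$ on $\mathbb P^{n-1}$. Hence $\vol(t)\geq L^n-t^n$.

Let $n<t<n+1$, $k\gg0$ and $nk<j<tk$. Then $W_j\neq0$, because $\vol(t)>0$. Let $\fb$ be the base ideal of $W_j$. The point $x$ lies in $\Nklt(\fb^{n/j})$, and $L-(n/j)kL$ is ample. As $x$ is a base point, Theorem \ref{standard}(a) shows that $\Nklt(\fb^{n/j})$ contains an irreducible curve through $x$. By Theorem \ref{standard}(c), every divisor $D\in|W_j|$ has multiplicity at least $j/n>k$ along this curve.

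Let $\pi$ be the blow-up of $x$, with exceptional divisor $P\cong\mathbb P^{n-1}$, and let $o\in P$ be a point on the strict transform of the curve. The effective divisor $\pi^*D-jP$ has multiplicity at least $k$ at $o$. So all forms coming from $W_j$ vanish to order at least $k$ at $o$. This imposes $\binom{k+n-2}{n-1}$ independent conditions on forms of degree $j$. Summing over $j$ and letting $k\to\infty$, we get
\[
\vol(t)\geq L^n-t^n+n(t-n)\qquad\text{for }n<t<n+1.
\]
Since $(L^n)^{1/n}\geq n+1$, integration over $[0,(L^n)^{1/n}]$ gives
\[
\int_0^\infty\vol(t)\,dt\geq\frac{n}{n+1}(L^n)^{1+1/n}+\frac n2>nL^n.\qedhere
\]
\end{proof}

\begin{prop}\label{away}
There are constants $c>0$ and $0<\theta<1$ such that, for all $m\gg0$,
\begin{enumerate}
\item $f_m(x)\geq c\,m^{1+1/(n+1)}$;
\item $s(E)\leq\theta A(E)$ for every divisor $E$ that computes $f_m(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
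Suppose that $\ell_E(A(E)T)\sim vT^{n+1}/(n+1)!$ as $T\to\infty$, with $v>0$. Then $a_i(E)/A(E)\sim((n+1)!\,i/v)^{1/(n+1)}$, and therefore
\begin{equation}\label{asymptotic}
\frac{S_m(E)}{A(E)}\sim\frac{n+1}{n+2}\Big(\frac{(n+1)!}{v}\Big)^{1/(n+1)}m^{1+1/(n+1)}.
\end{equation}
For $E=X$ we have $A(X)=1$ and $\ell_X(T)=\sum_{k<T}\dim R_k$, so $v=L^n$.

Next let $E_p$ be the exceptional divisor of the weighted blow-up of $x\in Y$ with integer weight $p$ on $\tau$ and weight $1$ on local coordinates of $X$. Then $A(E_p)=p+n$, and $\ord_{E_p}(\sum g_k)=\min_k(pk+\ord_x\bar g_k)$ for $g_k\in R_k$. By dominated convergence,
\begin{align*}
\ell_{E_p}(pT)&=\sum_{k<T}\Big(\dim R_k-h^0\big(X,kL\otimes\m_x^{\lceil p(T-k)\rceil}\big)\Big)\\
&=\frac{T^{n+1}}{n!}\int_0^1u^n\Big(L^n-\vol\Big(\frac{p(1-u)}{u}\Big)\Big)\,du+o(T^{n+1}).
\end{align*}
Substituting $u=(1+t/p)^{-1}$, we find that the constant $v$ for $E_p$ is
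\begin{align*}
v_p&=\Big(1+\frac np\Big)^{n+1}\Big(L^n-\frac{n+1}{p}\int_0^\infty\frac{\vol(t)\,dt}{(1+t/p)^{n+2}}\Big)\\
&=L^n+\frac{n+1}{p}\Big(nL^n-\int_0^\infty\vol(t)\,dt\Big)+O(p^{-2}).
\end{align*}
By Lemma \ref{gap}, we can fix $p$ with $0<v_p<L^n$. Then \eqref{asymptotic} proves (a), and it gives $\eta>0$ such that
\begin{equation}\label{better}
f_m(x)\geq(1+\eta)S_m(X)\qquad\text{for }m\gg0.
\end{equation}

To prove (b), let $E$ compute $f_m(x)$, and write $A=A(E)$ and $s=s(E)$. We have $s\leq A$ because $(Y,X)$ is log canonical. We claim that
\begin{equation}\label{compare}
\ord_Eg\leq\big(s+C_0(A-s)\big)\ord_Xg\qquad\text{for all }0\neq g\in R.
\end{equation}
Let $k=\ord_Xg$. If $k=0$, then $g|_X$ is a nonzero constant and $\ord_Eg=0$. If $k>0$, write $g=\tau^kg'$ near $x$. Then $g'|_X$ is the local equation of a nonzero section in $R_k$, so its order at $x$ is less than $C_0k$. By Theorem \ref{standard}(c) and (d), the pair $(Y,X+\frac{1}{C_0k}\operatorname{div}g')$ is log canonical at $x$. Thus $\ord_Eg'\leq C_0k(A-s)$, and the claim follows.

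By \eqref{maxmin} and \eqref{compare}, $S_m(E)\leq(s+C_0(A-s))S_m(X)$. Together with \eqref{better}, this gives
\[
(1+\eta)A\leq s+C_0(A-s)\leq A+C_0(A-s).
\]
So (b) holds with $\theta=1-\eta/C_0$.
\end{proof}

\section{Orders of vanishing along a center}\label{sec:center}

We now measure how much the elements of $R$ vanish at a general point of a center, in the directions of that center. Maximality bounds this quantity from above, and \eqref{hyp} bounds it from below.

Let $\mu\colon Y'\to Y$ be a projective birational morphism with $Y'$ smooth. Let $E\subset Y'$ be a prime divisor whose center $Z=\mu(E)$ satisfies $x\in Z\subseteq X$ and has dimension $d\geq1$. Write $s=s(E)$ and $a_i=a_i(E)$. We call a closed point $q\in E$ \emph{general} if $Z$ is smooth at $z=\mu(q)$, the map $E\to Z$ is smooth at $q$, and $E$ is the only component of $\mu^*X+K_{Y'/Y}$ through $q$. These points form a dense open subset of $E$.

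At a general point $q$, choose local coordinates
\[
w,\ u_1,\dots,u_{n-d},\ y_1,\dots,y_d
\]
on $Y'$ such that $E=\{w=0\}$ and the $y_j$ are pulled back from functions on $Y$ that restrict to local coordinates of $Z$ at $z$. Order the monomials $w^au^\alpha y^\beta$ by comparing the tuples $(a,|\beta|,\alpha,\beta)$ lexicographically, where $|\beta|$ is the sum of the entries of $\beta$. For $0\neq g\in R$, let $\nu(g)=(a,\alpha,\beta)$ be the exponent of the least monomial in the Taylor series of $\mu^*g$ at $q$. Then $a=\ord_Eg$ and $\nu(gg')=\nu(g)+\nu(g')$. So $\Gamma=\nu(R\setminus\{0\})$ is a subsemigroup of $\N^{n+1}$.

By Gaussian elimination, exactly $\ell_E(t)$ elements of $\Gamma$ have $a<t$. Hence we can list $\Gamma$ in increasing order as
\[
\gamma_i=(a_i,\alpha_i,\beta_i),\qquad i=1,2,\dots,
\]
and the subspace $V_i=\{g\mid\nu(g)\geq\gamma_i\}\cup\{0\}$ has codimension $i-1$ in $R$.

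\begin{lemma}\label{upper}
If $E$ computes $f_m(x)$, then there is a general point $q$ at which
\[
\sum_{i=1}^m|\beta_i|\leq d\,f_m(x).
\]
\end{lemma}

\begin{proof}
Let $p=\lfloor d\,f_m(x)\rfloor+1$, and suppose that $\sum_{i\leq m}|\beta_i|\geq p$ at every general point $q$. Let $F$ be the exceptional divisor of the weighted blow-up of $\{w=y_1=\dots=y_d=0\}$ near $q$, with weights $(p,1,\dots,1)$. Its center on $Y$ is the point $z=\mu(q)$, and $A(F)=pA(E)+d$. The order of a function along $F$ is the least value of $pa+|\beta|$ over the monomials of its Taylor series.

Every monomial of an element of $V_i$ has either $a\geq a_i+1$, or $a=a_i$ and $|\beta|\geq|\beta_i|$. So \eqref{maxmin} gives
\[
a_i(F)\geq\ord_FV_i\geq pa_i+\min\{p,|\beta_i|\}.
\]
Summing over $i\leq m$, we get $S_m(F)\geq pS_m(E)+p$. Since $p>d\,f_m(x)$,
\[
f_m(z)\geq\lambda:=\frac{pS_m(E)+p}{pA(E)+d}>f_m(x).
\]
The number $\lambda$ does not depend on $q$, and the points $z$ are dense in $Z$. By Proposition \ref{threshold}(b), $f_m\geq\lambda$ on all of $Z$. This is impossible because $x\in Z$.
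\end{proof}

For the lower bound we use the Brunn--Minkowski inequality \cite[Theorem 4.1]{Gar02}: for nonempty compact sets $K,K'\subset\mathbb R^d$, convex or not, Lebesgue measure satisfies
\[
\operatorname{vol}(K+K')^{1/d}\geq\operatorname{vol}(K)^{1/d}+\operatorname{vol}(K')^{1/d}.
\]

\begin{lemma}\label{lower}
Assume \eqref{hyp}, and let $0<\sigma<n+1$. There is a constant $C_1$, depending only on $X$, $L$ and $\sigma$, such that for all $E$ and $q$ as above and all $m$,
\[
\frac1d\sum_{i=1}^m|\beta_i|\geq\frac{\sigma}{s}\big(ma_m-S_m(E)\big)-C_1m.
\]
\end{lemma}

\begin{proof}
Put $\Gamma(a,\alpha)=\{\beta\mid(a,\alpha,\beta)\in\Gamma\}$ and $B_k=\Gamma(ks,0)$. These are finite subsets of $\N^d$. For any finite $B\subset\N^d$, put $r(B)=(d!\,\#B)^{1/d}$. Let $Q=[0,1]^d$, so that $B+Q$ has volume $\#B$. Fix $h$ such that $hL$ is very ample.

We first show that the sets $\Gamma(a,\alpha)$ grow with $a$. Suppose that the section $g\in R_k$ does not vanish identically on $Z$. Near $q$, the function $\mu^*g$ is a unit times $w^{ks}\mu^*\bar g$. Modulo $w$, the last factor is the Taylor series of $\bar g|_Z$ at $z$, which involves only the $y_j$. Hence $\nu(g)=(ks,0,\beta)$, where $\beta$ is the least exponent of $\bar g|_Z$. This has two consequences. First, $B_h$ contains $0$ and the unit vectors, so $\{0,1\}^d\subseteq B_{nh}$. Second, $\#B_k$ is at least the rank of the restriction map $R_k\to H^0(Z,kL|_Z)$. By Lemma \ref{hilbert}, we can therefore fix a multiple $k$ of $h$, independent of $E$ and $q$, such that
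\[
r(B_k)\geq\sigma l,\qquad\text{where }l=k+nh.
\]
As $\Gamma$ is a semigroup, $\Gamma(a+ls,\alpha)$ contains $\Gamma(a,\alpha)+B_k+\{0,1\}^d$. Thus
\[
\Gamma(a+ls,\alpha)+Q\supseteq\big(\Gamma(a,\alpha)+Q\big)+(B_k+Q),
\]
and the Brunn--Minkowski inequality gives
\begin{equation}\label{growth}
r\big(\Gamma(a+ls,\alpha)\big)\geq r\big(\Gamma(a,\alpha)\big)+\sigma l\qquad\text{if }\Gamma(a,\alpha)\neq\emptyset.
\end{equation}

We now pass from cardinalities to sums of exponents. Among subsets of $\mathbb R^d_{\geq0}$ of volume $\#B$, the integral of $|y|=y_1+\dots+y_d$ is least on the simplex $\{|y|\leq r(B)\}$. Therefore
\begin{equation}\label{moment}
I(B):=\frac{d\,r(B)^{d+1}}{(d+1)!}\leq\int_{B+Q}|y|\,dy=\sum_{\beta\in B}\Big(|\beta|+\frac d2\Big).
\end{equation}
From \eqref{growth} and $(r+\sigma l)^{d+1}\geq r^{d+1}+(d+1)\sigma l\,r^d$ we get
\[
I\big(\Gamma(a+ls,\alpha)\big)\geq I\big(\Gamma(a,\alpha)\big)+d\sigma l\cdot\#\Gamma(a,\alpha).
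\]
This also holds when $\Gamma(a,\alpha)$ is empty. Summing over $\alpha$ and iterating, we find that $I_a=\sum_\alpha I(\Gamma(a,\alpha))$ satisfies
\[
I_a\geq d\sigma l\cdot\#\{(i,j)\mid i,j\geq1,\ a_i+jls=a\}.
\]
Now sum over $a<a_m$. For each $i\leq m$, at least $(a_m-a_i)/(ls)-1$ integers $j\geq1$ satisfy $a_i+jls<a_m$. Also, every element of $\Gamma$ with $a<a_m$ is among $\gamma_1,\dots,\gamma_m$. With \eqref{moment}, this gives
\[
\sum_{i=1}^m\Big(|\beta_i|+\frac d2\Big)\geq\sum_{a<a_m}I_a\geq d\sigma l\sum_{i=1}^m\Big(\frac{a_m-a_i}{ls}-1\Big).
\]
The lemma follows with $C_1=\sigma l+\frac12$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

It remains to choose $m$ so that the two bounds of Section \ref{sec:center} are incompatible.

\begin{proof}[Proof of the Main Theorem]
Suppose that $x$ is a base point of $|K_X+L|$, and write $f_m=f_m(x)$. Let $\theta<1$ be as in Proposition \ref{away}. Choose
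\[
0<\sigma<n+1\quad\text{and}\quad0<\kappa<\frac1{n+1}\quad\text{with}\quad\sigma\kappa>\theta.
\]
There are infinitely many $m$ such that
\begin{equation}\label{jump}
f_m-f_{m-1}\geq\frac{1+\kappa}{m}\,f_m.
\end{equation}
Otherwise $f_m<(1-\frac{1+\kappa}{m})^{-1}f_{m-1}$ for all large $m$. This would give $f_m=O(m^{1+\kappa})$, contrary to Proposition \ref{away}(a).

Take a large $m$ satisfying \eqref{jump}. By Proposition \ref{threshold}(c), $f_m$ is computed by a divisor $E$ whose center has positive dimension. We have $S_m(E)=A(E)f_m$ and $S_{m-1}(E)\leq A(E)f_{m-1}$. Hence $a_m(E)\geq A(E)(f_m-f_{m-1})$, and \eqref{jump} gives
\[
ma_m(E)-S_m(E)\geq\kappa A(E)f_m.
\]
By Lemmas \ref{upper} and \ref{lower} and Proposition \ref{away}(b),
\[
f_m\geq\sigma\kappa\,\frac{A(E)}{s(E)}\,f_m-C_1m\geq\frac{\sigma\kappa}{\theta}\,f_m-C_1m.
\]
Since $\sigma\kappa/\theta>1$, the ratio $f_m/m$ is bounded along an infinite sequence of $m$. This contradicts Proposition \ref{away}(a).
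\end{proof}

\appendix

\section{Hilbert functions of subvarieties}\label{sec:hilbert}

The center in Section \ref{sec:proof} changes with $m$. For this reason Lemma \ref{lower} needs a form of asymptotic Riemann--Roch whose error term does not depend on the subvariety.

\begin{lemma}\label{hilbert}
Let $hL$ be very ample, and let $Z\subseteq X$ be a subvariety of dimension $d\geq1$ with $L^d\cdot Z\geq(n+1)^d$. For every positive multiple $k$ of $h$, the rank $\rho$ of the restriction map $R_k\to H^0(Z,kL|_Z)$ satisfies
\[
(d!\,\rho)^{1/d}\geq(n+1)k-\big((n+1)h\big)^{n+1}.
\]
\end{lemma}

\begin{proof}
Put $e=((n+1)h)^d$ and $k=jh$. We may assume that $j\geq e$, since otherwise the right side is negative. In the embedding defined by $hL$ we have $\deg Z\geq e$. General linear forms $\xi_0,\dots,\xi_d$ define a finite map $Z\to\mathbb P^d$ of degree $\deg Z$. For a further general linear form $\xi$, the function $\xi/\xi_0$ is a primitive element of the corresponding extension of function fields. So the products of $\xi^i$ with the monomials of degree $j-i$ in $\xi_0,\dots,\xi_d$, for $0\leq i<e$, are linearly independent on $Z$. There are at least $e(j-e)^d/d!$ of them. Hence $(d!\,\rho)^{1/d}\geq(n+1)h(j-e)$, and the lemma follows from $e\leq((n+1)h)^n$.
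\end{proof}

\end{document}
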